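\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}

\title{Minimising sequences and the Calabi flow\\ on ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider ruled surfaces $\mathbf{P}(\mathcal{M}\oplus\mathcal{O})$, with $\deg\mathcal M<0$, over curves of genus at least two. In every K\"ahler class we prove that the Calabi flow from an arbitrary initial metric converges to the decomposition found by Sz\'ekelyhidi, smoothly on compact subsets of the extremal pieces. We also prove that every circle invariant minimising sequence of the Calabi functional converges to this decomposition, and we give a stability estimate of optimal order.
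\end{abstract}

\section{Introduction}

Calabi~\cite{Cal} proposed to single out a metric in a K\"ahler class by minimising the $L^2$-norm of the scalar curvature, either directly or along a parabolic flow. For classes with no extremal metric Donaldson~\cite{Don04,Don05} made two predictions. The infimum should be computed by test-configurations, and the flow should break the manifold into pieces which either carry complete extremal metrics or collapse. The infimum has now been determined, in terms of geodesic rays and the non-Archimedean K-energy, by Xia~\cite{Xia}, Hisamoto~\cite{His} and Li-Wang~\cite{LW}. Much less is known about the geometry. Chen-Li-Wang-Zheng~\cite{CLWZ} recently showed that on a K\"ahler surface the flow exists for all time, and that it converges whenever a smooth minimiser is available, possibly after a jump of the complex structure. They leave open the construction of the limit in the remaining, singular, case.

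We construct this limit on the standard family of unstable examples. Let $\Sigma$ be a curve of genus at least two, let $\mathcal{M}$ be a line bundle of degree $-d<0$ on it, and put $\kappa=(2\,\mathrm{genus}(\Sigma)-2)/d$. The surface $X=\mathbf{P}(\mathcal{M}\oplus\mathcal{O})$ has a zero section $\Sigma_0$, an infinity section $\Sigma_\infty$ and a fibre class $C$, and $\mathbf{C}^*$ acts on it by rotating and dilating the fibres. Every K\"ahler class is a multiple of $\Omega_m=2\pi(dC+m\Sigma_\infty)$ for some real $m>0$. For genus two and $d=1$, Sz\'ekelyhidi~\cite{Sz} proved that there \emph{exists} a minimising sequence which breaks $X$ into at most three pieces. He also showed that the Calabi flow finds this decomposition if the initial metric comes from the momentum construction, so that it is determined by one function of one variable. Our first result says that the decomposition is forced.

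\begin{thm}\label{thm:seq}
Define $1<r_1<r_2$ by
\[ \kappa=\frac{4r_1(r_1^2+r_1+1)}{(r_1+1)(r_1-1)^3}=\frac{6r_2(r_2+1)}{(r_2-1)^3}. \]
Let $\omega_i\in\Omega_m$ be any $S^1$-invariant minimising sequence for the Calabi functional.
\begin{enumerate}
\item If $m+1<r_1^2$ then, after dilations, $\omega_i$ converges to an extremal metric on $X$.
\item If $r_1^2\leqslant m+1\leqslant r_2^2$ then, after two different sequences of dilations, $\omega_i$ converges to complete extremal metrics on $X\setminus\Sigma_\infty$ and on $X\setminus\Sigma_0$. These account for the whole volume.
\item If $m+1>r_2^2$ then there are again two such limits, and the remaining volume lies in a third piece, whose fibres become infinitely long and thin cylinders.
\end{enumerate}
The limits are explicit and do not depend on the sequence. On the extremal pieces the metrics and their inverses converge in $L^p_{loc}$ for all $p<\infty$.
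\end{thm}

The precise form of the convergence is given in Definition~\ref{defn:conv}. The extremal metrics in the first case are those of T{\o}nnesen-Friedman~\cite{TF}, and for $\kappa=2$ the thresholds are the ones in~\cite{Sz}. For the flow we need no symmetry at all, and the convergence is smooth.

\begin{thm}\label{thm:flow}
Let $\omega_t$ be the Calabi flow starting from an arbitrary K\"ahler metric in $\Omega_m$. Then the conclusions of Theorem~\ref{thm:seq} hold for $\omega_t$ as $t\to\infty$, and on the extremal pieces the convergence is in $C^\infty_{loc}$.
\end{thm}

In the first case convergence up to automorphisms is known by~\cite{CLWZ}, and earlier by Guan~\cite{Guan} under the momentum construction. In the other two cases we know of no previous result beyond~\cite{Sz}.

Sections~\ref{sec:metrics} and~\ref{sec:explicit} set up notation and extend the explicit minimisers of~\cite{Sz} to all $\kappa$. In Section~\ref{sec:min} we find an integral identity for circle invariant metrics. It bounds the deviation of a metric from the minimiser by the square root of its excess Calabi energy. In Section~\ref{sec:conv} we turn this into convergence in holomorphic coordinates and prove Theorem~\ref{thm:seq}. The main point of Section~\ref{sec:flow} is that every Calabi flow becomes circle invariant as $t\to\infty$. Smooth convergence is proved in Section~\ref{sec:smooth}. Theorem~\ref{thm:flow} uses the long time existence theorem of~\cite{CLWZ}, while Theorem~\ref{thm:seq} does not.

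One would like to have Theorem~\ref{thm:seq}, up to automorphisms, for all minimising sequences. We do not prove this: the non-invariant sequences that we treat are those given by the flow. Also, on the collapsing piece our control is only in an integral sense.

\section{Metrics on the ruled surface}\label{sec:metrics}

Put $b=m+1$ and let $\pi:X\to\Sigma$ be the projection. Let $\chi$ denote the constant curvature metric of area $2\pi d$ on $\Sigma$, and also its pullback. Then $\Ric(\chi)=-\kappa\chi$, and $dA=\chi/(2\pi d)$ is a probability measure. Choose a Hermitian metric on $\mathcal M$ such that $s=\log|\cdot|^2$ satisfies $\ddb s=\chi$ on $X^\circ=X\setminus(\Sigma_0\cup\Sigma_\infty)$. We write $z$ for a point of $\Sigma$, $w$ for a fibre coordinate, $\theta=\arg w$ and $\xi=w\partial_w$.

On $X^\circ$ every metric in $\Omega_m$ has the form $\omega=\ddb f$, where $f-s$ extends smoothly over $\Sigma_0$ and $f-bs$ over $\Sigma_\infty$. Let $\mathcal H$ be the space of these potentials. We set $S=\tr_\omega\Ric$, $\Delta=\tr_\omega\ddb$ and
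\[ d\mu=\frac{\omega^2}{8\pi^2d},\qquad d\nu=\frac{\omega\wedge\chi}{4\pi^2d},\qquad \lambda=\tr_\omega\chi,\qquad V=\frac1\lambda,\qquad q=|\xi|^2. \]
Thus $\omega$ is $q\,ds\wedge d\theta$ on the fibres and $V\chi$ on their orthogonal complement, and $d\mu=V\,d\nu$. The $L^2(\mu)$-norm is written $\|\cdot\|$. It defines the Mabuchi distance on $\mathcal H$, and by Darvas~\cite{Dar} there is an absolute constant $C$ with
\begin{equation}\label{eq:darvas}
C^{-1}\dist(f,f')^2\leqslant\int(f-f')^2\,(d\mu+d\mu')\leqslant C\,\dist(f,f')^2.
\end{equation}
Here and below, objects attached to a second potential $f'$ carry a prime.

We have the pointwise identity
\begin{equation}\label{eq:cw}
|\Ric|^2\omega^2=S^2\omega^2-2\,\Ric\wedge\Ric,
\end{equation}
and the Chern-Lu formula $\Delta\lambda=|\nabla\partial\pi|^2+\langle\Ric,\chi\rangle+\kappa\lambda^2$. Integrating them gives
\begin{equation}\label{eq:apriori}
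\|\Ric\|+\|\lambda\|+\|\nabla\partial\pi\|\leqslant C(1+\|S\|).
\end{equation}

Let $\bar f(s)$ be the average of $f$ over a level set of $s$, with respect to $dA\,d\theta/2\pi$. Its derivative $\bar x(s)$ increases from $1$ to $b$, and $\bar x(s_0)=1+\nu\{s<s_0\}$. We say that $\omega$ is \emph{centred at} $x_0\in(1,b)$ if $\bar x(0)=x_0$. This can always be arranged by a unique dilation. If $\|S\|$ and $\|S'\|$ are bounded then
\begin{equation}\label{eq:xbar}
\int_{\mathbf R}(\bar x-\bar x')^2\,ds\leqslant\int(f-f')(d\nu'-d\nu)\leqslant C\,\dist(f,f').
\end{equation}
Indeed the middle term is the Dirichlet integral of $f-f'$ along the fibres, and the second inequality follows from (\ref{eq:darvas}) and (\ref{eq:apriori}), as $d\nu=\lambda\,d\mu$.

\subsubsection*{Circle invariant metrics}
If $f$ is $S^1$-invariant then $x=\partial_sf$ is the moment map, and invariant functions on $X$ are functions of $(z,x)\in\Sigma\times[1,b]$. Let $u(z,x)=xs-f$ be the fibrewise Legendre transform. Write $\Delta_\Sigma$ and $\nabla$ for the Laplacian and gradient of $\chi$ at fixed $x$, normalised so that $\int F\Delta_\Sigma F\,dA=-\int|\nabla F|^2dA$. Then $\omega$ takes LeBrun's form~\cite{LeB}
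\[ \omega=V\chi+q^{-1}i\partial x\wedge\bar\partial x,\qquad V=x-\Delta_\Sigma u,\qquad q^{-1}=u_{xx}. \]
On invariant functions $d\nu=dx\,dA$, $d\mu=V\,dx\,dA$ and $V\Delta F=\Delta_\Sigma F+(qVF_x)_x$. Since $\Ric=-\kappa\chi-\ddb\log(qV)$ we get
\begin{gather}
-SV=\Delta_\Sigma\log(qV)+(qV)_{xx}+\kappa,\label{eq:scal}\\
V_{xx}+\Delta_\Sigma(1/q)=0,\qquad \int_\Sigma V\,dA=x.\label{eq:closed}
\end{gather}
The functions $V$ and $q/((x-1)(b-x))$ are smooth and positive on $\Sigma\times[1,b]$, and $q_x=1$ at $x=1$, $q_x=-1$ at $x=b$.

The momentum construction~\cite{HS} is the case $f=f(s)$. Then $V=x$, and $q=\Theta(x)$ can be any function with the properties just listed. We call $\Theta$ a \emph{momentum profile}. The scalar curvature is
\[ S(\Theta)=-\frac{\kappa+(x\Theta)''}{x}. \]
In the notation of~\cite{Sz}, $x=1+\tau$ and $\Theta=\phi/2$.

\section{Explicit minimisers}\label{sec:explicit}

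For $\kappa=2$ the function in the next proposition was found in~\cite{Sz}. The lower bound on the slope will be important in Section~\ref{sec:flow}.

\begin{prop}\label{prop:model}
There is a $C^2$ function $\Psi\geqslant0$ on $[1,b]$ with $\Psi(1)=\Psi(b)=0$, $\Psi'(1)=1$ and $\Psi'(b)=-1$, such that $S_*=S(\Psi)$ is concave, is affine on each component of $\{\Psi>0\}$, and has slope at least some $c_*>0$. In the three cases of Theorem~\ref{thm:seq} the zero set of $\Psi$ in $(1,b)$ is respectively empty, $\{\sqrt b\}$ and $[r_2,b/r_2]$.
\end{prop}

\begin{proof}
The two functions of $r$ in Theorem~\ref{thm:seq} decrease from $\infty$ to $0$ on $(1,\infty)$, and the first is the smaller, so $r_1<r_2$ are well defined. We construct $P_*=x\Psi$. The function $-(\kappa+P'')/x$ is affine exactly when $P$ is a quartic with $x^2$-coefficient $-\kappa/2$, and then its slope is $-12$ times the leading coefficient. The involution $\widetilde P(x)=b^{-2}x^4P(b/x)$ preserves such quartics and exchanges the boundary conditions at $1$ and $b$.

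\emph{Case 1.} Put $c=\sqrt b<r_1$ and $P_*=(x-1)(b-x)(\alpha(x^2+b)+\beta x)$, where
\[ \alpha=\frac{\kappa/2+(b+1)/(b-1)}{b^2+4b+1}>0,\qquad \beta=\frac1{b-1}-\alpha(b+1). \]
This is positive on $(1,b)$ if and only if $2c\alpha+\beta>0$. That inequality simplifies to $\kappa(c+1)(c-1)^3<4c(c^2+c+1)$, which says $c<r_1$. The slope of $S_*$ is $12\alpha$.

\emph{Case 2.} For $c>1$ let $P_c=(x-1)(c-x)^2(\alpha x+\beta)$, where now
\[ \alpha=\frac{(2c+1)/(c-1)^2-\kappa/2}{c^2+4c+1},\qquad \beta=\frac1{(c-1)^2}-\alpha>0. \]
Then $P_c'(1)=1$, and $P_c>0$ on $(1,c)$ if and only if $\alpha c+\beta\geqslant0$, which simplifies to $c\leqslant r_2$. Take $c=\sqrt b$, and let $P_*$ be $P_c$ on $[1,c]$ and $\widetilde P_c$ on $[c,b]$. The function $P_*/x^2$ is even in $\log(x/c)$ and has a double zero at $c$, so $P_*$ is $C^2$. On $[1,c]$ it is the product of the even function $(c-x)^2/x$ and of $\alpha x+\beta-\alpha-\beta/x$. Hence the jump of $S_*'$ at $c$ has the sign of $\alpha c^2+\beta$, and this is non-positive exactly when $c\geqslant r_1$. So $S_*$ is concave. Its least slope is attained on the last interval and equals $12c^2\beta/b^2>0$.

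\emph{Case 3.} Take $c=r_2$, so that $P_c=(x-1)(c-x)^3/(c-1)^3$. Let $P_*$ be $P_c$ on $[1,c]$, zero on $[c,b/c]$ and $\widetilde P_c$ on $[b/c,b]$. It is $C^2$, its third derivative jumps upwards at both junctions, and $S_*=-\kappa/x$ in the middle. So $S_*$ is concave, and its least slope is as in Case 2.
\end{proof}

Given $x_0\in[1,b]$, define $x_*(s)$ and $f_*(s)$ by
\[ \frac{dx_*}{ds}=\Psi(x_*),\quad x_*(0)=x_0,\qquad f_*(s)=\int_0^sx_*. \]
If $\Psi(x_0)=0$ then $x_*$ is constant. Otherwise it sweeps out the component $I$ of $\{\Psi>0\}$ containing $x_0$, and $\omega_*=\ddb f_*$ is an extremal metric of volume $\int_Ix\,dx$ on a surface $X_*$. Here $X_*$ is $X$ if $I=(1,b)$, and otherwise it is $X\setminus\Sigma_\infty$ or $X\setminus\Sigma_0$, according as $I$ adjoins $1$ or $b$. The metric is complete, since $\Psi$ vanishes to at least second order at interior zeros.

\begin{defn}\label{defn:conv}
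A sequence $\omega_i\in\Omega_m$ \emph{converges to the minimiser} if the following hold for every $x_0\in(1,b)$, after centring the $\omega_i$ at $x_0$.
\begin{enumerate}
\item[(a)] If $\Psi(x_0)>0$ then $\omega_i\to\omega_*$ and $\omega_i^{-1}\to\omega_*^{-1}$ in $L^p_{loc}(X_*)$ for all $p<\infty$.
\item[(b)] If $\Psi(x_0)=0$ then $q_i\to0$ in $L^1_{loc}(X^\circ)$.
\item[(c)] $\nu_i\{|V_i-\bar x_i|>\delta\}\to0$ for every $\delta>0$.
\end{enumerate}
\end{defn}

By (b) the circle orbits in the third piece shrink, so the fibres there, which keep their area, become infinitely long. Condition (c) identifies the metric in the base direction on all the pieces as $\bar x\chi$. Theorems~\ref{thm:seq} and~\ref{thm:flow} assert convergence in this sense.

\section{Minimising the Calabi functional}\label{sec:min}

Put $\sigma^2=\int_1^bS_*^2\,x\,dx$ and define the \emph{excess} $E(f)=\|S\|^2-\sigma^2$. Let $\mathcal K$ be the Mabuchi functional, normalised by $\delta\mathcal K=-\int S\,\delta f\,d\mu$. In~\cite{Sz} the infimum of the Calabi functional is found using test-configurations. We use geodesics instead, as in Chen~\cite{Chen}, since this also shows that $S$ cannot concentrate.

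\begin{lem}\label{lem:lower}
For every $f\in\mathcal H$ we have $\|(|S|-\max|S_*|)_+\|^2\leqslant E(f)$. Moreover $\inf E=0$.
\end{lem}

\begin{proof}
Let $h$ be a smooth concave function obtained by mollifying $S_*$. Fix a potential $f_0(s)$ with Legendre transform $u_0(x)$, and let $f_T$ have Legendre transform $u_0-Th$ and momentum profile $\Theta_T$. Then $\partial_Tf_T=h(x)$, and
\[ \frac{d}{dT}\mathcal K(f_T)=-\int hS_*\,x\,dx+\int h''(x\Theta_T-P_*)\,dx\leqslant-\int hS_*\,x\,dx-\int h''P_*\,dx. \]
The right hand side tends to $-\sigma^2$ as $h\to S_*$, because $P_*S_*''=0$.

Let $Tv$ be the initial velocity of the weak geodesic from $f$ to $f_T$, parametrised by $[0,1]$. Then $|Tv|\leqslant\sup|f_T-f|$ and $\|Tv\|=\dist(f,f_T)$, and by Berman-Berndtsson~\cite{BB} we have $\mathcal K(f_T)-\mathcal K(f)\geqslant-T\int Sv\,d\mu$. Letting $T\to\infty$ and then $h\to S_*$, we obtain functions $v$ with
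\[ |v|\leqslant\max|S_*|+o(1),\qquad\|v\|\leqslant\sigma+o(1),\qquad\int Sv\,d\mu\geqslant\sigma^2-o(1). \]
So $\|S-v\|^2\leqslant E(f)+o(1)$, which gives the inequality. Finally $\Psi$ is an $H^2$-limit of momentum profiles, so $\inf E=0$.
\end{proof}

Minimising sequences are therefore those with $E\to0$. Their rigidity comes from the following identity.

\begin{prop}\label{prop:identity}
Every $S^1$-invariant metric in $\Omega_m$ satisfies
\begin{multline*}
\iint\left[\frac{x^2}{V}\big(|\nabla\log V|^2+|\nabla\log q|^2\big)+2q\Big(\frac{xV_x}{V}-1\Big)^2+\kappa\frac{(V-x)^2}{V}\right]dx\,dA\\
=\iint xS\,(V-x)\,dx\,dA.
\end{multline*}
\end{prop}

\begin{proof}
We multiply (\ref{eq:scal}) by $x^2/V-x$ and integrate. Write $y=V_x/V$. Then
\[ \frac{(qV)_{xx}}V=q_{xx}+2(qy)_x+2qy^2-\frac{qV_{xx}}V. \]
Integrating by parts on $\Sigma$, and using (\ref{eq:closed}) in the second line, we find
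\[\begin{aligned}
\int\frac{\Delta_\Sigma\log(qV)}V\,dA&=\int\frac{|\nabla\log V|^2+\nabla\log V\cdot\nabla\log q}{V}\,dA,\\
-\int\frac{qV_{xx}}V\,dA=\int\frac qV\,\Delta_\Sigma\frac1q\,dA&=\int\frac{|\nabla\log q|^2-\nabla\log V\cdot\nabla\log q}{V}\,dA.
\end{aligned}\]
The cross terms cancel. On each fibre the boundary conditions give
\[ \int_1^bx^2\big(q_{xx}+2(qy)_x+2qy^2\big)dx=-(1+b^2)+\int_1^b2q(xy-1)^2dx. \]
Next, $P(x)=\int qV\,dA$ has the same boundary values and derivatives as $P_*$, so $-\int xP''dx=1+b^2$, which cancels the boundary term. Finally $\int(x^2/V-x)\,dA=\int(V-x)^2/V\,dA$ by (\ref{eq:closed}).
\end{proof}

\begin{thm}\label{thm:stab}
There is a constant $C$ such that every $S^1$-invariant metric in $\Omega_m$ with $E\leqslant1$ satisfies
\[ \|S-S_*(x)\|+\Big\|\frac xV-1\Big\|+\int|q-\Psi(x)|\,d\mu\leqslant C\sqrt E,\qquad \|q\|+\|q_x\|\leqslant C. \]
\end{thm}

\begin{proof}
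Averaging (\ref{eq:scal}) over $\Sigma$ gives $\int(S-S_*)V\,dA=(P_*-P)''$. Since $S_*$ is concave and $P_*S_*''=0$,
\begin{equation}\label{eq:angle}
\int(S-S_*)S_*\,d\mu=-\int_1^bP\,S_*''\geqslant0.
\end{equation}
Hence $\|S-S_*\|^2\leqslant E$, and it follows that $|P-P_*|\leqslant C\sqrt E$.

Let $J$ be the left hand side in Proposition~\ref{prop:identity}. By (\ref{eq:closed}) we may replace $S$ by $S-S_*(x)$ on the right, and then the Cauchy-Schwarz inequality gives $J\leqslant b\sqrt{EJ/\kappa}$. Therefore
\[ \kappa\|x/V-1\|^2\leqslant J\leqslant b^2E/\kappa. \]

We have $q=|\partial x|^2$, and the gradient $\xi$ of $x$ is holomorphic. So $q\,q_x^2\leqslant|\partial q|^2\leqslant q\,|\ddb x|^2$, and
\[\begin{gathered}
\|\ddb x\|^2=\int\Ric(\xi,\bar\xi)\,d\mu\leqslant\|\Ric\|\,\|q\|,\\
\|q\|^2=-\int x\big(q\Delta x+\langle\partial q,\partial x\rangle\big)d\mu\leqslant3b\,\|q\|\,\|\ddb x\|.
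\end{gathered}\]
With (\ref{eq:apriori}) this bounds $\|q\|$ and $\|q_x\|$.

It remains to compare $q$ with its average $P/x$. Let $e=\min(1,|\log q-\int\log q\,dA|)$. On each slice the Sobolev embedding $W^{1,1}(\Sigma)\subset L^2(\Sigma)$ gives
\[\begin{aligned}
\int e^2V\,dA&\leqslant C\Big(\int|\nabla\log q|\,dA\Big)^2+\int_{V>2x}V\,dA\\
&\leqslant C\int\frac{|\nabla\log q|^2+(V-x)^2}{V}\,dA,
\end{aligned}\]
so $\|e\|^2\leqslant CJ$. The values at two points of one slice satisfy $|q_1-q_2|\leqslant(q_1+q_2)(e_1+e_2)$. Integrating over both points against $V\,dA$, and then over $x$, we get $\int|q-P/x|\,d\mu\leqslant C\|q\|\,\|e\|\leqslant C\sqrt E$.
\end{proof}

\begin{rem}
The power of $E$ cannot be improved. If $\zeta\neq0$ is smooth with compact support in $\{\Psi>0\}$, then momentum profiles approximating $\Psi+\epsilon\zeta$ have excess of order $\epsilon^2$.
\end{rem}

\section{Convergence of minimising sequences}\label{sec:conv}

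Theorem~\ref{thm:stab} is expressed in the coordinate $x$, which depends on the metric. We now return to the fixed coordinate $s$.

\begin{lem}\label{lem:weak}
Let $f_i$ be an invariant minimising sequence with $\bar f_i(0)=0$ and $\bar x_i(0)\to x_0\in[1,b]$. Along a subsequence, for almost every $z$, we have $x_i(z,\cdot)\to x_*$ in $C^1_{loc}(\mathbf R)$. If $\Psi(x_0)>0$ then also $f_i(z,\cdot)\to f_*$ locally uniformly.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:stab}, $\iint(V_i-x)^2/V_i\,dx\,dA\to0$. So $V_i\to x$ and $1/V_i\to1/x$ in $L^1(dx\,dA)$, and $q_i\to\Psi$ in measure. On each fibre
\[ |q_i(z,x_1)-q_i(z,x_2)|^2\leqslant\int_1^b(q_i)_x^2V_i\,dx\,\Big(|x_1-x_2|+\int_1^b\Big|\frac1{V_i}-\frac1x\Big|dx\Big), \]
and the first factor is bounded in $L^1(\Sigma)$. It follows that $\sup_x|q_i-\Psi|\to0$ in measure on $\Sigma$. Also $\Delta_\Sigma u_i=x-V_i$, so $u_i-\int u_i\,dA\to0$ in $L^1(dx\,dA)$. After passing to a subsequence both convergences hold on almost every fibre.

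Positivity of $\omega_i$ shows that at fixed $s$ the Laplacian of $f_i$ in $z$ is at least $-b$. Hence
\begin{equation}\label{eq:green}
\int|f_i(z,s)-\bar f_i(s)|\,dA\leqslant C\quad\text{for all }s.
\end{equation}
By compactness of plurisubharmonic functions we may assume that $f_i\to f_\infty$ in $L^1_{loc}(X^\circ)$ and on almost every fibre. Since $\partial_sx_i=q_i(z,x_i)$, on almost every fibre $x_i$ converges in $C^1_{loc}$ to $x_\infty=\partial_sf_\infty$, and $\partial_sx_\infty=\Psi(x_\infty)$. Passing to the limit in (\ref{eq:green}) and dividing by $s$, we see that $x_\infty(z,\pm\infty)$ do not depend on $z$. So either $x_\infty$ is a single constant, which is a zero of $\Psi$, or all the $x_\infty(z,\cdot)$ sweep out the same component $I$ of $\{\Psi>0\}$.

As $\int x_\infty(z,0)\,dA=x_0$, the first alternative holds exactly when $\Psi(x_0)=0$, and then $x_\infty=x_0$. In the second, $u_i(z,\cdot)$ converges on $I$ to the Legendre transform of $f_\infty(z,\cdot)$. By the first paragraph this does not depend on $z$, and the normalisations give $f_\infty=f_*$.
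\end{proof}

The next proposition is stated so that it also applies to the flow.

\begin{prop}\label{prop:conv}
Let $f_i\in\mathcal H$ be a minimising sequence such that
\begin{enumerate}
\item[(i)] $\dist(f_i,f_i')\to0$ for some invariant minimising sequence $f_i'$,
\item[(ii)] the push-forward of $\mu_i$ by $V_i$ tends weakly to $x\,dx$ on $[1,b]$,
\item[(iii)] $\sup_i\mu_i\{q_i>k\}\to0$ as $k\to\infty$.
\end{enumerate}
Then $\omega_i$ converges to the minimiser. Moreover, in (a) the weak limits of the measures $|\Ric_i|^2d\mu_i$ have no atoms on $X_*$.
\end{prop}

\begin{proof}
The limits are unique, so we may pass to subsequences freely.

\emph{Step 1: weak convergence.} Apply the same dilation and add the same constant to $f_i$ and $f_i'$, so that $\omega_i$ is centred at $x_0$ and $f_i'$ has average zero on $\{s=0\}$. By Lemma~\ref{lem:weak}, $\bar x_i'$ subconverges to a solution of $dx/ds=\Psi(x)$. By (\ref{eq:xbar}) and monotonicity $\bar x_i$ has the same pointwise limit, which is therefore $x_*$. Since $\nu_i\{|s|<L\}=\bar x_i(L)-\bar x_i(-L)$, this proves (b).

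Put $v_i=f_i-f_i'$. By (\ref{eq:darvas}) it tends to zero in $L^2(\mu_i+\mu_i')$. For smooth $\zeta$ on $X$, integration by parts and the Cauchy-Schwarz inequality give
\[ \Big|\int\zeta\,(d\mu_i-d\mu_i')\Big|^2\leqslant C_\zeta\int v_i\,(d\mu_i'-d\mu_i)\to0. \]
Lemma~\ref{lem:weak} gives $\mu_i'\{s<s_0\}\to(x_*(s_0)^2-1)/2$ for all $s_0$. So the set $U=\{s<0\}=\{\bar x_i<x_0\}$ has $\mu_i(U)\to(x_0^2-1)/2$, while $\nu_i(U)=x_0-1$. By (ii) the push-forward of $\nu_i$ by $V_i$ tends to $dx$, since both have mass $b-1$. Therefore
\begin{multline*}
\int_U(V_i-x_0)_+d\nu_i+\int_{X\setminus U}(x_0-V_i)_+d\nu_i\\
=\mu_i(U)-x_0\nu_i(U)+\int_X(x_0-V_i)_+d\nu_i\to0.
\end{multline*}
As $x_0$ is arbitrary, (c) follows.

From now on $\Psi(x_0)>0$. We know that $v_i\to0$ in $\mu_i'$-measure, that $V_i'\to x$ in $L^1(dx\,dA)$, and that $s\mapsto x_i'(z,s)$ converges in $C^1_{loc}$ to a diffeomorphism onto $I$. So $v_i\to0$, and hence $f_i\to f_*$, in Lebesgue measure. By compactness of quasi-plurisubharmonic functions on $X$, it follows that $\omega_i\to\omega_*$ as currents on $X_*$, and that $f_i-f_*$ is bounded above on compact subsets of $X_*$.

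\emph{Step 2: $L^p$ bounds.} We use an auxiliary Monge-Amp\`ere equation and the integral method of Chen-Cheng~\cite{ChCh} (compare also~\cite{DJL}), with a barrier which localises the estimate to one piece. We drop the index $i$ and treat the case $I=(1,c)$, $X_*=X\setminus\Sigma_\infty$. The other non-compact case is symmetric. If $X_*=X$ one takes $\omega_0\in\Omega_m$ below and discards $\{|s|>L\}$.

Fix a small $\delta>0$ and a smooth K\"ahler metric $\omega_0=\ddb f_0(s)$ on $X$ with moment interval $[1,c-2\delta]$. Put
\[ \eta=f_0-f,\qquad F=\log\frac{\omega^2}{\omega_0^2},\qquad\tau=\tr_{\omega_0}\omega,\qquad\hat\tau=\tr_\omega\omega_0=\tau e^{-F}. \]
The function $\eta$ is smooth on $X_*$, is uniformly bounded below on compact subsets, and tends to $-\infty$ along $\Sigma_\infty$ with a logarithmic pole. For a constant $C_0$ depending only on $\omega_0$,
\begin{equation}\label{eq:AY}
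\Delta\eta=\hat\tau-2,\qquad|\Delta F+S|\leqslant C_0\hat\tau,\qquad\Delta\log\tau\geqslant\frac{\Delta_0F}{\tau}-C_0\hat\tau,
\end{equation}
the last being the Aubin-Yau inequality. Fix $A\geqslant\max(C_0+2,1/\delta)$ and consider the compact set
\[ B_k=\{\eta\geqslant k\}\cup\{F+A\eta\geqslant k\}\cup\{|S|\geqslant k\}. \]

We claim that $\limsup_i\mu(B_k)\to0$ as $k\to\infty$. By (ii), sets of small $\nu$-measure have small $\mu$-measure. So we may discard $\{s<-L\}$ for large $L$, and the fibres over a set of small area. Lemma~\ref{lem:weak}, Egorov's theorem and convexity in $s$ then give $f'\geqslant f_0+\delta|s|-C$ on what remains. Since $F\leqslant\log(qV)+|s|+C$, on this set
\[ \eta\leqslant C-v,\qquad F+A\eta\leqslant C+\log(qV)-Av. \]
The claim now follows from (ii), (iii) and the bounds on $\|v\|$ and $\|S\|$.

By the claim and Lemma~\ref{lem:lower}, taking first $k$ and then $i$ large, there is a smooth $h>0$ on $X$ with $h\geqslant|S|+2A+1$ on $B_k$ and with $\|h\|$ as small as we like. By Yau's theorem~\cite{Yau} we can solve
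\[ (\omega_0+\ddb\psi)^2=(h/\epsilon)^2\omega^2,\qquad\sup\psi=0, \]
where $\epsilon\leqslant1$ is a fixed multiple of $\|h\|$. Then $\Delta\psi\geqslant2h/\epsilon-\hat\tau$. So $Z=A\eta+\epsilon\psi$ satisfies
\begin{equation}\label{eq:barrier}
\Delta(Z\pm F)\geqslant\hat\tau+1-C\,\mathbf 1_{X\setminus B_k},\qquad\Delta_0Z\geqslant-A\tau.
\end{equation}
Constants may now depend on $k$, but not on $i$. The maximum of $Z+F$ is attained outside $B_k$, so
\begin{equation}\label{eq:Fupper}
Z+F\leqslant k.
\end{equation}

Given $p\geqslant2$, fix $a\geqslant1+\max(p,C_0,2A)$, and put
\[ \Phi=\log\tau+a(Z-F),\qquad G=aZ-(a-1)F. \]
Then $\Delta_0F\geqslant-2A\tau-\Delta_0G/(a-1)$, so (\ref{eq:AY}) and (\ref{eq:barrier}) give
\[ \Delta\Phi\geqslant\hat\tau+1-C\,\mathbf 1_{X\setminus B_k}-\frac{\Delta_0G}{(a-1)\tau}. \]
We integrate this against $e^{p\Phi}d\mu$. The weight vanishes to high order along $\Sigma_\infty$, so we can integrate by parts. The left hand side gives $-p\int e^{p\Phi}|\partial\Phi|^2d\mu$. For the last term we use $\tau^{-1}e^{p\Phi}d\mu=e^{(p-1)\Phi+G}d\mu_0$ and $|\partial\Phi|_0^2\leqslant\tau|\partial\Phi|^2$ to get
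\[\begin{aligned}
\int e^{(p-1)\Phi+G}\Delta_0G\,d\mu_0&=-\int e^{(p-1)\Phi+G}\big(|\partial G|_0^2+(p-1)\langle\partial\Phi,\partial G\rangle_0\big)d\mu_0\\
&\leqslant\frac{(p-1)^2}4\int e^{p\Phi}|\partial\Phi|^2d\mu.
\end{aligned}\]
This is absorbed, because $a-1\geqslant p$. We are left with
\[ \int e^{p\Phi}d\mu\leqslant C\int_{\{\hat\tau\leqslant C\}\setminus B_k}e^{p\Phi}d\mu, \]
where
\[ e^{p\Phi}d\mu=\tau^pe^{paZ-(pa-1)F}d\mu_0=\hat\tau^pe^{paZ-(pa-p-1)F}d\mu_0. \]
On $\{\hat\tau\leqslant C\}\setminus B_k$ we have $Z\leqslant Ak$ and $e^{-F}\leqslant\hat\tau^2\leqslant C$, so $\int e^{p\Phi}d\mu\leqslant C$. By (\ref{eq:Fupper}), for compact $K\subset X_*$ it follows that
\[ \int_K(\tau^p+\hat\tau^p)\,e^{2pa\epsilon\psi}d\mu_0\leqslant C. \]
Since $a$ does not depend on $k$, we can choose $k$ so that $2pa\epsilon$ is less than half of Tian's $\alpha$-invariant~\cite{Tian87} of $\omega_0$. Then $\int e^{-2pa\epsilon\psi}d\mu_0\leqslant C$, and so $\tau$ and $\hat\tau$ are bounded in $L^{p/2}(K)$.

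\emph{Step 3: strong convergence.} In a coordinate ball in $X_*$ let $g_i$ be the matrix of $\omega_i$. For a constant vector field $e$ we have $\Delta|e|^2=|\nabla e|^2-\Ric(e,\bar e)$. Integrating against a cutoff function and using Step 2, we bound $\int|\nabla e|^2d\mu_i$ locally. So $g_i$ is bounded in $W^{1,1}_{loc}$, and it converges in measure to its weak limit. With Step 2 this proves (a).

By H\"older's inequality $\Ric_i=-\ddb\log\det g_i$ is bounded in $L^{3/2}_{loc}$. Hence $\log\det g_i$ is bounded in $W^{2,3/2}_{loc}$ and converges in $W^{1,2}_{loc}$. The identity $(\ddb F)^2=-\ddb(i\partial F\wedge\bar\partial F)$ now shows that $\Ric_i\wedge\Ric_i$ converges weakly to a smooth form. The last assertion follows from (\ref{eq:cw}) and Lemma~\ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
Apply Proposition~\ref{prop:conv} with $f_i'=f_i$. Conditions (ii) and (iii) hold by Theorem~\ref{thm:stab}.
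\end{proof}

\section{The Calabi flow}\label{sec:flow}

We write the flow as $\partial_tf=S$. By~\cite[Theorem 1.1]{CLWZ}, on a compact K\"ahler surface it has a unique smooth solution on $[0,\infty)$ for every smooth initial metric. By standard parabolic theory the solution depends smoothly on the initial data. Let $\D v=\bar\partial\nabla^{1,0}v$. For a family of flows $f_{t,r}$, Calabi~\cite{Cal} and Calabi-Chen~\cite{CC} showed that
\begin{equation}\label{eq:CC}
\frac d{dt}\|S\|^2=-2\|\D S\|^2,\qquad\frac d{dt}\|\partial_rf\|^2=-2\|\D\partial_rf\|^2.
\end{equation}
In particular the flow does not increase lengths of paths, distances, or $\|\partial_\theta f\|$.

It follows that $\mathcal K(f_{t,1})-\mathcal K(f_{t,0})$ is bounded in $t$. As $d\mathcal K/dt=-\|S\|^2$, the limit of $\|S\|$ is the same for all flows (compare Streets~\cite{Str}), and so it is the infimum. Thus $E\to0$ along every flow.

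Fix a flow $f_t$, and a family $f_{t,r}$ with $f_{t,1}=f_t$ such that $f_t'=f_{t,0}$ is invariant. We check the three conditions of Proposition~\ref{prop:conv} along any sequence $t_i\to\infty$. The idea for the first is that the flow eventually follows the destabilising geodesic rays, and that these contract the orbits of the circle. We make this precise on spaces of holomorphic sections, in the spirit of~\cite{Don05}.

\begin{prop}\label{prop:inv}
Let $f^\theta$ denote the rotation of $f$ by $\theta$. Then $\max_\theta\dist(f_t,f_t^\theta)\to0$ as $t\to\infty$, and condition (i) holds.
\end{prop}

\begin{proof}
Choose $\ell$ which bounds, for all $t$, both $\|\partial_\theta f_t\|$ and the length of $r\mapsto f_{t,r}$. Suppose first that $b$ is rational, and let $k$ run over positive integers with $kb\in\mathbf Z$. The sections of $\mathcal O(kb\Sigma_\infty-k\Sigma_0)$ form the space
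\[ \mathcal V_k=\bigoplus_{j=k}^{kb}H^0(\Sigma,\mathcal M^{-j}) \]
of holomorphic functions on $X^\circ$, and $\xi$ acts on the $j$-th summand as multiplication by $j$. The inner products $H$ on $\mathcal V_k$ form a symmetric space of non-positive curvature. We write its tangent vectors as $-kH(A\cdot,\cdot)$, give them the squared norm $\tr(A^2)/(dk^2)$, and call the distance $\dist_k$.

Fix an invariant volume form $d\mu_0$ on $X$ and let $\Hilb(f)=\int|\cdot|^2e^{-kf}d\mu_0$. We use two known facts as $k\to\infty$. First, for an orthonormal basis $e_\alpha$, the measures $(dk^2)^{-1}\sum|e_\alpha|^2e^{-kf}d\mu_0$ converge to $d\mu$, uniformly over compact families of $f$~\cite{Bou,Tian90}. The derivative of $\Hilb$ in the direction $v$ is the Toeplitz operator of $v$, so its norm is at most $\|v\|+o(1)$. Second, $\dist_k(\Hilb f,\Hilb\tilde f)\to\dist(f,\tilde f)$, by Chen-Sun~\cite{CS12}. The choice of volume form changes $\dist_k$ only by $O(1/k)$.

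Let $\mathcal F^j$ be the sum of the summands of weight at least $j$. Given $H$, let $E_j$ be the orthogonal complement of $\mathcal F^{j+1}$ in $\mathcal F^j$, and define the geodesic ray
\[ \gamma_H(T)=\bigoplus_je^{-kTS_*(j/k)}H|_{E_j}. \]
By the Riemann-Roch theorem its speed $\sigma_k$ tends to $\sigma$. For $l\geqslant j$, the squared norm of a linear map $E_j\to E_l$ is multiplied along the ray by at most $e^{-c_*(l-j)T}$, where $c_*$ is as in Proposition~\ref{prop:model}. This has two consequences.

First, write $\xi=\Lambda+U$, where $\Lambda=j$ on $E_j$ and $U\mathcal F^j\subset\mathcal F^{j+1}$. The circle orbit of an inner product has velocity $\pm i(\xi-\xi^*)/k$. Along the ray $\Lambda$ stays self-adjoint, so the speed of the orbit is a fixed multiple of the Hilbert-Schmidt norm of $U$. Since $\Hilb$ is equivariant, for $H=\Hilb(f_t)$ we get
\begin{equation}\label{eq:contract}
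\dist_k\big(\gamma_H(T),\gamma_H(T)^\theta\big)\leqslant\pi\ell e^{-c_*T/2}+o(1).
\end{equation}

Second, automorphisms of $\mathcal V_k$ preserving the filtration have bounded norm along $\gamma_H$. They act transitively on inner products, so all the rays $\gamma_H$ are asymptotic. Let $\beta$ be their common Busemann function multiplied by $-\sigma_k$. Its gradient at $H$ is $\dot\gamma_H(0)$ (see~\cite{BGS}). The function $T\mapsto\dist_k(\tilde H,\gamma_H(T))^2-\sigma_k^2T^2$ is convex, with slope $-2(\beta(\tilde H)-\beta(H))$ at infinity. Hence
\begin{equation}\label{eq:buse}
\dist_k(\tilde H,\gamma_H(T))^2\leqslant\dist_k(\tilde H,H)^2+\sigma_k^2T^2-2T\big(\beta(\tilde H)-\beta(H)\big).
\end{equation}

We can compute $\beta$ along the invariant flow. There the $E_j$ are the weight spaces, and we take $e_\alpha$ of weight $j_\alpha$. The function $\varrho_\alpha=|e_\alpha|^2e^{-kf_t'}$ satisfies $\xi\varrho_\alpha=(j_\alpha-kx)\varrho_\alpha$. One integration by parts then gives $\int(j_\alpha/k-x)^2\varrho_\alpha\,d\mu_0=O(1/k)$. So by (\ref{eq:angle}),
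\[ \frac d{dt}\beta(\Hilb f_t')=\frac1{dk^2}\sum_\alpha S_*\Big(\frac{j_\alpha}k\Big)\int S'\varrho_\alpha\,d\mu_0\longrightarrow\int S_*(x)S'\,d\mu'\geqslant\sigma^2. \]

Now fix $T$ and $n$, and let $H_i=\Hilb(f_{iT})$ for $0\leqslant i\leqslant n$. As $\beta$ is $\sigma_k$-Lipschitz, $\beta(H_n)-\beta(H_0)\geqslant nT\sigma^2-2\sigma\ell-o(1)$. Summing (\ref{eq:buse}) over consecutive pairs gives
\[ \frac1n\sum_{i=1}^n\dist_k(H_i,\gamma_{H_{i-1}}(T))^2\leqslant\epsilon_n^2+o(1),\qquad\epsilon_n^2=\frac Tn\Big(\int_0^{nT}E(f_t)\,dt+4\sigma\ell\Big). \]
Combining this with (\ref{eq:contract}) and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:nearly}
\min_{1\leqslant i\leqslant n}\max_\theta\dist(f_{iT},f_{iT}^\theta)\leqslant C\big(\epsilon_n+\ell e^{-c_*T/2}\big)
\end{equation}
with an absolute constant $C$.

If $b$ is irrational, choose a small $\delta>0$ with $(b+\delta)/(1+\delta)$ rational. Run the same argument for the potentials $f_{t,r}+\delta s$, the function $S_*(\cdot-\delta)$, and real $k$ such that $k(1+\delta)$ and $k(b+\delta)$ are integers. Only integrals of the velocities of these paths, for $t\leqslant nT$, enter the argument, and they change by $O(\delta)$. Letting $\delta\to0$ with the help of (\ref{eq:darvas}) gives (\ref{eq:nearly}) again.

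Since $E(f_t)\to0$ we have $\epsilon_n\to0$. Also $\max_\theta\dist(f_t,f_t^\theta)$ is non-increasing and $T$ is arbitrary, so the first claim follows.

The completion of $\mathcal H$ is a CAT(0) space of finite energy potentials, in which decreasing approximations converge~\cite{Dar,Dar17}. The circumcentre of the orbit of $f_t$ is an invariant point of it. Approximating this from above by smooth potentials and averaging over the circle, we see that the distance from $f_t$ to the smooth invariant potentials tends to zero. So for each $\epsilon>0$ there is an invariant flow which stays within $\epsilon$ of $f_t$ for all large $t$. Its excess tends to zero, and a diagonal argument gives (i).
\end{proof}

For the second condition we carry information from $f_t'$ to $f_t$ along the family $f_{t,r}$. This use of (\ref{eq:CC}) is inspired by Chen-Sun~\cite{CS14}.

\begin{lem}\label{lem:transport}
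Let $G$ be smooth with compact support in $(0,\infty)$. The derivative of $\int G(\lambda)\,d\mu$ in a direction $v$ is at most $C\|\D v\|$ in absolute value, where $C$ depends only on $G$ and a bound for $\|S\|$. Consequently condition (ii) holds.
\end{lem}

\begin{proof}
Let $W=\partial\pi(\nabla^{1,0}v)$, a section of $\pi^*T\Sigma$, and let $\partial W$ and $\bar\partial W$ be its covariant derivatives. Then $|\bar\partial W|^2\leqslant\lambda|\D v|^2$ and $\langle\partial W,\partial\pi\rangle=\langle\partial\lambda,\partial v\rangle+\langle\ddb v,\chi\rangle$. So the derivative in question is
\[ \int\big(G(\lambda)\Delta v-G'(\lambda)\langle\ddb v,\chi\rangle\big)d\mu=-\int G'(\lambda)\langle\partial W,\partial\pi\rangle\,d\mu. \]
It is enough to show that $\int\lambda^{1/2}|\partial W|\,d\mu\leqslant C\epsilon$ whenever $\epsilon>\|\D v\|$.

The bundle $\pi^*T\Sigma$ has curvature $-\kappa\chi$, so in a unitary frame
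\[ \nabla_{\bar j}\langle\nabla_jW,W\rangle-\nabla_j\langle\nabla_{\bar j}W,W\rangle=|\partial W|^2-|\bar\partial W|^2+\kappa\lambda|W|^2. \]
Divide by $R=(|W|^2+\epsilon^2\lambda^2)^{1/2}$ and integrate by parts. Using $\epsilon\lambda|W|\leqslant R^2/2$ we get
\begin{multline*}
\int\Big[\Big(1-\frac{|W|^2}{2R^2}\Big)\big(|\partial W|^2-|\bar\partial W|^2\big)+\kappa\lambda|W|^2\Big]\frac{d\mu}R\\
\leqslant\frac\epsilon2\int|\partial\lambda|\big(|\partial W|+|\bar\partial W|\big)\frac{d\mu}R.
\end{multline*}
Since $R\geqslant\epsilon\lambda$ and $|\partial\lambda|^2\leqslant\lambda|\nabla\partial\pi|^2$, it follows from (\ref{eq:apriori}) that
\[ \int\Big(\frac14|\partial W|^2+\kappa\lambda|W|^2\Big)\frac{d\mu}R\leqslant\int\big(2|\bar\partial W|^2+\epsilon^2|\partial\lambda|^2\big)\frac{d\mu}R\leqslant C\epsilon. \]
Also $\lambda R\leqslant\lambda|W|^2/R+\epsilon\lambda^2$, so $\int\lambda R\,d\mu\leqslant C\epsilon$. The Cauchy-Schwarz inequality now gives the required bound.

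By (\ref{eq:CC}), both $\|\D S(f_t)\|^2$ and $\int_0^1\|\D\partial_rf_{t,r}\|^2dr$ are integrable in $t$. Choose $\tilde t_i\in[t_i,t_i+1]$ along which the second tends to zero. Move from $f_{t_i}$ to $f_{\tilde t_i}$ along the flow, and then to $f'_{\tilde t_i}$ along the family. This changes $\int G(\lambda)\,d\mu$ by $o(1)$, so (ii) follows from Theorem~\ref{thm:stab}.
\end{proof}

\begin{lem}\label{lem:q}
The integral $\int(1+q)^{2/3}d\mu$ is bounded along the flow, so condition (iii) holds.
\end{lem}

\begin{proof}
The function $h=\xi f$ is smooth on $X$, with $\nabla^{1,0}h=\xi$ and $\mathrm{Im}\,h=-\frac12\partial_\theta f$. The integral $\int h^2d\mu$ does not depend on $f$, since its variation is $\int(2h\,\xi v+h^2\Delta v)\,d\mu=0$. So $\|h\|$ is bounded along the flow.

Put $Q=1+q$ and $J=\int Q^{2/3}d\mu$. From $\Delta q=|\nabla\xi|^2-\Ric(\xi,\bar\xi)$ and $|\partial q|^2\leqslant q|\nabla\xi|^2$ we get
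\[ 9\Delta Q^{1/3}\geqslant Q^{-2/3}|\nabla\xi|^2-3Q^{1/3}|\Ric|, \]
so $\int Q^{-2/3}|\nabla\xi|^2d\mu\leqslant CJ^{1/2}$. Since $q=\bar\xi h$, integration by parts gives
\[ J\leqslant C+\int Q^{-1/3}\,\bar\xi h\,d\mu\leqslant C+C\int|h|\,Q^{-1/3}|\nabla\xi|\,d\mu\leqslant C+CJ^{1/4}.\qedhere \]
\end{proof}

By Proposition~\ref{prop:conv}, $\omega_{t_i}$ converges to the minimiser whenever $t_i\to\infty$.

\section{Smooth convergence}\label{sec:smooth}

It remains to improve the convergence in (a). We first show that $L^p$ control of a metric passes to all smaller scales when the Ricci curvature is small in $L^2$. Let $B\subset\mathbf C^2$ be the closed unit ball. Call a K\"ahler metric $g=(g_{j\bar k})$ on $B$ \emph{good} if
\[ \|g-\mathrm{Id}\|_{L^8(B)}+\|g^{-1}-\mathrm{Id}\|_{L^8(B)}\leqslant1, \]
and call $\int_B|\Ric|^2\omega^2$ its \emph{energy}. The energy is unchanged when the metric is scaled.

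\begin{lem}\label{lem:compact}
Let $g_i$ be good metrics whose energies tend to zero. Then a subsequence converges in $L^8(\frac14B)$, together with the inverses, to a smooth metric $g$ with $C_1^{-1}\leqslant g\leqslant C_1$ and $|\partial g|\leqslant C_1$, where $C_1$ is an absolute constant.
\end{lem}

\begin{proof}
By~\cite{CKNS} there are smooth plurisubharmonic functions $\psi_i$ vanishing on $\partial B$ with $(\ddb\psi_i)^2=(|\Ric_i|^2+1/i)\,\omega_i^2$. Then $\Delta_i\psi_i\geqslant|\Ric_i|$. By~\cite{ACKPZ}, $\int_Be^{-\psi}$ is uniformly bounded for plurisubharmonic $\psi$ with zero boundary values and sufficiently small Monge-Amp\`ere mass. Applying this to large multiples of $\psi_i$ shows that $e^{-\psi_i}\to1$ in every $L^p$.

The function $\tr g_i+\tr g_i^{-1}$ is a sum of squared norms of holomorphic vector fields and $1$-forms, so the Laplacian of its logarithm is at least $-|\Ric_i|$. Thus $v_i=\log(\tr g_i+\tr g_i^{-1})+\psi_i$ is a subsolution of $\det(g_i)\Delta_i$. This is a divergence form operator whose coefficient matrix has the same eigenvalues as $g_i$. Trudinger~\cite{Tru} proved that for such an operator in $\mathbf R^n$, if the matrix and its inverse are bounded in $L^p$ with $p>n$, then subsolutions are bounded above in the interior by the $L^2$-norm of their positive part. So on $\frac12B$ we have
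\[ \tr g_i+\tr g_i^{-1}\leqslant Ce^{-\psi_i}. \]

As in Step 3 of Proposition~\ref{prop:conv}, a subsequence converges there in every $L^p$, together with the inverses, to a closed form $g$ with $C^{-1}\leqslant g\leqslant C$. The Ricci forms tend to zero in $L^1$, so $\log\det g$ is bounded and pluriharmonic. A solution of the complex Monge-Amp\`ere equation with bounded Laplacian and positive H\"older continuous right hand side satisfies interior $C^{2,\alpha}$ estimates~\cite{Wang}. The Schauder estimates finish the proof.
\end{proof}

Fix a small $\rho>0$. For a limit $g$ as in the lemma choose a linear map $L$ with $L^*(g(0))=\rho^2\mathrm{Id}$. Then $\rho^{-2}L^*g$ is within $O(\rho)$ of the identity on $B$, and
\begin{equation}\label{eq:L}
\|L\|\leqslant C_1\rho\leqslant\rho^{3/4}\leqslant\tfrac14,\qquad\|L^{-1}\|\leqslant C_1/\rho.
\end{equation}
Arguing by contradiction we therefore obtain the following, which can be iterated.

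\begin{lem}\label{lem:iterate}
There is an $\epsilon_0>0$ such that if $g$ is good and has energy at most $\epsilon_0$, then $\rho^{-2}L^*g$ is good for some linear map $L$ satisfying (\ref{eq:L}).
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $t_i\to\infty$ and $\Psi(x_0)>0$. For each $i$ apply to the whole flow the dilation which centres $\omega_{t_i}$ at $x_0$. If $\tilde t_i\in[t_i-1,t_i]$, then the further dilation needed to centre $\omega_{\tilde t_i}$ is bounded. Otherwise the two functions $\bar x$ would differ by a definite amount on longer and longer intervals, contradicting (\ref{eq:xbar}). So along a subsequence $\omega_{\tilde t_i}$ converges to a dilation of $\omega_*$, in the sense of Proposition~\ref{prop:conv}.

Work in a coordinate ball in $X_*$ and set
\[ N=\sum_{j=1}^5|\partial^jg|_g^{1/j}, \]
where $\partial^jg$ is the tensor of $j$-th coordinate derivatives, measured with $g$ itself. This is invariant under affine changes of coordinates and scales like an inverse length. We claim that $N$ is bounded on compact subsets for $t\in[t_i-\frac12,t_i]$, uniformly in $i$.

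Suppose not. By moving to a nearby point where $N$ is twice as large, for as long as this is possible, we find $p_i$ in a compact set and $\tilde t_i\in[t_i-1,t_i]$ with $N_i=N(p_i,\tilde t_i)\to\infty$ and
\[ N\leqslant2N_i\quad\text{on }\{|p-p_i|\leqslant N_i^{-1/2}\}\times[\tilde t_i-N_i^{-4},\tilde t_i]. \]
By Proposition~\ref{prop:conv}, a fixed affine rescaling of $\omega_{\tilde t_i}$ around $p_i$ is good and has energy at most $\epsilon_0$ for large $i$. Iterating Lemma~\ref{lem:iterate}, we get affine maps $L_{i,k}$ with $L_{i,k}(0)=p_i$ and $\mathrm{diam}\,L_{i,k}(B)\leqslant C\rho^{3k/4}$, such that
\[ g_{i,k}=\rho^{-2k}L_{i,k}^*\,g(\tilde t_i) \]
is good for all $k\geqslant k_0$. Since the Ricci curvature does not concentrate, the energy of $g_{i,k}$ tends to zero when $i$ and $k$ both tend to infinity.

Let $c>0$ be small and choose $k_i$ with $\rho c<\rho^{k_i}N_i\leqslant c$. For each $j\geqslant1$ Lemma~\ref{lem:compact} applies to $g_{i,k_i-j}$. Scaling down by $j$ steps, we find that $g_{i,k_i}$ subconverges in $L^8(B)$ to a metric $g_\infty$ with $|\partial g_\infty|_{g_\infty}\leqslant C\rho^j$. As $j$ is arbitrary, $g_\infty$ is constant.

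On the other hand $L_{i,k_i}(B)$ has diameter $O(N_i^{-3/4})$. So $g_{i,k_i}$ is the final slice of a rescaled Calabi flow on $B\times[-1,0]$, with $N\leqslant2c$ everywhere and $N(0,0)>\rho c$. A good metric is comparable to the identity at some point of $B$. If $c$ is small, the bound on $N$ extends this comparison to all of $B$, and then to $B\times[-1,0]$, because $|\partial_tg|_g\leqslant CN^4$. So five spatial derivatives of $g$ are bounded. By the K\"ahler condition the flow has the form
\[ \partial_tg_{j\bar k}+g^{a\bar b}g^{e\bar l}\partial_a\partial_{\bar b}\partial_e\partial_{\bar l}\,g_{j\bar k}=\mathcal Q(g^{-1},\partial g,\partial^2g,\partial^3g) \]
with $\mathcal Q$ polynomial. Interior parabolic Schauder estimates therefore bound all derivatives of $g_{i,k_i}$ near the origin. Hence $g_\infty$ has $N(0)\geqslant\rho c$, which is a contradiction.

This proves the claim. Together with (a), it bounds $g$ and $g^{-1}$ locally on $[t_i-\frac12,t_i]$, and the same Schauder estimates bound all derivatives of $\omega_{t_i}$ on compact sets. So $\omega_{t_i}\to\omega_*$ in $C^\infty_{loc}(X_*)$.
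\end{proof}

\end{document}
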